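# Stacking for Intersections of Halfspaces: From Exponential to Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

When labels are determined by an intersection of $k$ halfspaces and inputs are standard Gaussian in $\mathbb R^d$, the known guarantees for learning to error $\varepsilon$ are exponential either in $k$ or in $1/\varepsilon$. We remove this barrier with an algorithm that runs in time
$$d^{O(1)}\min\bigl\{(k/\varepsilon)^{O(\log 2k)},\ 2^{O(k)}\varepsilon^{-O(1)}\bigr\}.$$
The bound is always quasi-polynomial, and it is polynomial when $k=O(\log(d/\varepsilon))$. The algorithm makes many short random searches for frequencies that predict the label, stacks the results on held-out data, and restarts the surviving searches at twice the frequency. It also tolerates arbitrary one-sided label noise, at cost $(2d)^{O(\log(k/\varepsilon))}$. For $k=1$, this answers a question of Diakonikolas, Ren and Zarifis on reliable learning in the worst case over the bias, and the exponent matches their statistical query lower bound up to a constant. Polynomial time for all $k$ in the noiseless problem remains open.

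## 1 Introduction

A single halfspace can be learned by linear programming. An intersection of halfspaces is much harder, because a negative example does not say which constraint it violates. The problem is cryptographically hard under arbitrary input distributions (Klivans and Sherstov, 2009), and Gaussian inputs have long served as its benchmark case. There, Klivans, O'Donnell and Servedio (2008) obtained time $d^{O(\log k/\varepsilon^2)}$, and Vempala (2010b) obtained
$$\operatorname{poly}(d,k,1/\varepsilon)+d\cdot\min\bigl\{k^{O(\log k/\varepsilon^4)},\ (k/\varepsilon)^{O(k)}\bigr\}.$$
One facet may account for only a $1/k$ share of the negative examples, so resolving individual facets calls for $\varepsilon\le 1/k$. At that accuracy all these bounds are exponential in $k$. We know of no subexponential guarantee in this regime.

We cast our pruning and final selection steps in a form used in Bayesian computation. Faced with a multimodal posterior, Yao, Vehtari and Gelman (2020) do not try to make a sampler mix. They launch many runs, let each get stuck, and weight the runs to optimize a held-out predictive score. Duplicated and useless runs then do little harm. It matters only that each relevant mode is found by some run.

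Our multimodal landscape is the modulus of
$$\Phi(\xi)=\mathbb E\bigl[y\,e^{i\xi\cdot x}\bigr],\tag{1}$$
which measures how well a sinusoid of frequency $\xi$ predicts the label $y$. A facet produces a ridge of $|\Phi|$ along its normal. Locating that ridge to within a fixed distance at frequency $s$ determines the normal to accuracy of order $1/s$. We therefore follow all ridges outward from the origin, doubling $s$ at each stage. Two obstacles arise.

- The analytic obstacle is that a ridge might vanish over a long range of frequencies, through cancellation with other facets. We show that this cannot happen, because all positive examples lie on one side of the facet.
- The computational obstacle is that a random search rarely succeeds, so the number of runs multiplies at every stage. We show that stacking cuts the runs back to a fixed polynomial number without losing a ridge.

Section 2 describes the method, and Section 3 illustrates the ridges. Section 4 covers earlier work. Section 5 states the guarantees, and Section 6 compares them with previous bounds. The proofs are in Appendix A.

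## 2 An Approach to Learning a Polytope: Parallel Frequency Search and Stacking

### 2.1 Searching and Reweighting Across Scales

We observe independent copies of $(x,y)$, with $x\sim\gamma=N(0,I_d)$ and $y\in\{0,1\}$. The target is an unknown set
$$K=\bigcap_{\ell=1}^k\{x:v_\ell\cdot x\le b_\ell\},\qquad |v_\ell|=1,\qquad \Pr(y=1,\ x\notin K)=0.\tag{2}$$
In the *noiseless* case, $y=\mathbf 1_K(x)$. In the *one-sided* case, only (2) is assumed, so the labels inside $K$ are arbitrary. There are no assumptions on margins, offsets or angles. We are given $k$ and $\varepsilon\in(0,1/2]$, and all other parameters are set in Section 2.2.

Call $\xi$ *heavy* if $|\Phi(\xi)|\ge\tau$. With $h_\alpha$ the orthonormal Hermite polynomials, define the local coefficients
$$a_\alpha(c)=\mathbb E\bigl[y\,e^{ic\cdot x}h_\alpha(x)\bigr].$$
A hat denotes an estimate from fresh data.

**Step 0: Projection.** Estimate $\mathbb Ey$ to within $\varepsilon/8$. If the estimate is at most $3\varepsilon/8$, return the empty set.

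In the noiseless case, estimate $\Sigma=\operatorname{Cov}(x\mid y=1)$, and let $W$ be spanned by the eigenvectors of the $\min(k,d)$ smallest eigenvalues of $\hat\Sigma$. In the one-sided case, let $W=\mathbb R^d$. Steps 1–3 use only the projection of $x$ on $W$, which we identify with $\mathbb R^n$.

Set $\mathcal L_0=\{0\}$, and repeat Steps 1–3 for $j=0,\dots,J-1$. Write $I_j$ for the set of integers in $[2^j,2^{j+1}]$.

**Step 1: Parallel runs.** The *centers* are the points $c=t\tilde v$ with $t\in I_j$ and $\tilde v\in\mathcal L_j$. At each center, estimate $a_\alpha(c)$ for $|\alpha|\le M$, and make $\lceil e^{9M}\rceil$ independent runs. A run does the following.

1. Draw $q$ uniformly from $\{1,\dots,M\}$, and form $p(z)=\sum_{|\alpha|=q}\hat a_\alpha(c)z^\alpha/\sqrt{\alpha!}$.
2. Draw a standard complex Gaussian vector $z\in\mathbb C^n$, normalized by $\mathbb E|z_1|^2=1$. Let $V$ be the longer of $\operatorname{Re}\nabla p(z)$ and $\operatorname{Im}\nabla p(z)$.
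3. Draw $U$ uniformly from $[-R,R]$, and return $c+UV/|V|$. If $V=0$, return $c$.

Let $\Xi$ consist of all centers and all returned points.

**Step 2: Stacking the runs.** For each $\xi\in\Xi$, estimate $\hat a=(\hat a_\alpha(\xi))_{|\alpha|\le m}$ and fit the local predictor
$$g_\xi(x)=|\hat a|^{-1}e^{-i\xi\cdot x}\sum_{|\alpha|\le m}\hat a_\alpha h_\alpha(x).$$
It has norm one in $L^2(\gamma)$. Discard $\xi$ if $\hat a=0$. Nonnegative weights $w$ incur the prediction loss
$$\mathbb E\Bigl|y-\sum_\xi w_\xi g_\xi(x)\Bigr|^2=\mathbb Ey-2w\cdot A+w^\top\Gamma w,\tag{3}$$
where $A_\xi=\operatorname{Re}\mathbb E[y\bar g_\xi]$ and $\Gamma_{\xi\xi'}=\operatorname{Re}\mathbb E[g_\xi\bar g_{\xi'}]$.

Estimate $A$ and $\Gamma$ on held-out data, and start from $w=0$. While some $\xi$ satisfies $(\hat A-\hat\Gamma w)_\xi\ge2\eta$, add $\eta$ to $w_\xi$. Allow at most $\lfloor\eta^{-2}\rfloor+1$ updates.

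**Step 3: Moving to the next scale.** Set $\mathcal L_{j+1}=\{\xi/t:w_\xi>0,\ t\in I_j\}$.

**Step 4: Stacking the halfspaces.** After the last stage, form a dictionary $\mathcal H$. It contains the empty set and all sets $\{x:\tilde v\cdot x>\tilde b\}$, where $\tilde v\in\bigcup_j\mathcal L_j$ and $\tilde b\in[-B,B]$ is a multiple of $\beta/2$.

Draw a held-out sample, with empirical distribution $\mathbb P_N$ and empirical mean $\mathbb E_N$. Retain those $H\in\mathcal H$ with $\mathbb P_N(y=1,\ x\in H)\le3\beta$. For simplex weights $w$ on the retained sets, $P_w=\sum_Hw_H\mathbf 1_H$ is a stacked prediction that the label is negative. We evaluate it by the regularized log score
$$\Psi(w)=\mathbb E_N\bigl[(1-y)\log(\lambda+P_w(x))\bigr].$$
Start with all weight on the empty set. While some retained $H$ satisfies
$$\mathbb E_N\!\left[\frac{(1-y)\mathbf 1_H(x)}{\lambda+P_w(x)}\right]>2,\tag{4}$$
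multiply $w$ by $1-\lambda^2/2$ and add $\lambda^2/2$ to $w_H$. Return $\hat K=\{x:P_w(x)=0\}$, which is an intersection of halfspaces.

### 2.2 Implementation

**Parameters.** Logarithms are natural unless marked otherwise. Set
$$\lambda=\frac{\varepsilon}{8k},\qquad T=\lceil5\lambda^{-3}\rceil,\qquad \beta=\frac{\varepsilon}{8T},\qquad B=\sqrt{2\log(1/\beta)},$$
$$L=10^{15}\log(1/\beta),\qquad \tau=e^{-L},\qquad \eta=\tau/8,\qquad J=\lfloor\log_2(1/\tau)\rfloor,$$
$$R=10^6\sqrt L,\qquad \rho=R/100,\qquad M=\lceil2R^2\rceil,\qquad m=\lceil2\rho^2\rceil.$$
Thus $1/\tau=(k/\varepsilon)^{O(1)}$ and $M=O(\log(k/\varepsilon))$. The constants are chosen for easy verification, and we make no claim of practicality.

**Sample sizes.** We take enough data for the following to hold.

- **(E1)** With probability at least $0.98$, the estimate of $\mathbb Ey$ has the stated accuracy and, if $\hat\Sigma$ is computed, $\|\hat\Sigma-\Sigma\|_{\rm op}\le\tau^6/2$.
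- **(E2)** At each stage, conditionally on the past and with probability at least $1-\tau^2/2$, every estimated coefficient vector has Euclidean error at most $\tau^2$, and every entry of $\hat A$ and $\hat\Gamma$ has error at most $\tau^3$.
- **(E3)** With probability at least $0.99$, for every union $S$ of at most $T$ members of $\mathcal H$, the empirical probabilities of $\{y=1,\ x\in S\}$ and $\{x\notin K\cup S\}$ are within $\beta$ of the true ones.

**Cost.** We count samples and real arithmetic operations, allowing elementary functions, Gaussian and uniform draws, and symmetric eigendecomposition. Appendix A.6 shows that the total cost, including (E1)–(E3), is polynomial in $d$, $1/\tau$ and $\binom{n+M}{M}$.

## 3 Ridges: Unbroken, Pinched, and Missing

Three examples explain the design. In each, the label depends only on $x_1$, so $\Phi(\xi_1,\xi')=\Phi(\xi_1e_1)e^{-|\xi'|^2/2}$. The ridge has constant width however far out we go. Write $\phi$ for the standard normal density.

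(i) *An unbroken ridge.* If $y=\mathbf 1\{x_1\le b\}$, then $|\Phi(se_1)|\sim\phi(b)/s$ as $s\to\infty$. Accuracy of order $1/s$ in the normal costs only a factor $s$ in signal strength.

(ii) *A pinched ridge.* For a thin slab $y=\mathbf 1\{|x_1|\le h\}$, we have $\Phi(se_1)\approx2\phi(0)\sin(hs)/s$, which has zeros. For this reason Step 1 tries a whole octave of frequencies.

(iii) *A missing ridge.* If $\mathbb E[y\mid x]=(1+\cos\omega x_1)/2$, then
$$\Phi(se_1)=\tfrac12e^{-s^2/2}+\tfrac14e^{-(s-\omega)^2/2}+\tfrac14e^{-(s+\omega)^2/2}.$$
For large $\omega$, no trail of heavy frequencies leads from the origin to the informative modes. Here no halfspace contains all positive examples. Lemma 1 shows that condition (2) excludes such gaps.

## 4 Related Work

Stacking is due to Wolpert (1992), and its form with nonnegative least squares weights to Breiman (1996). From Yao, Vehtari and Gelman (2020) we take its use on many stuck runs of a single computation, together with the observation that it is insensitive to duplicated and poor runs. They stack once, to improve prediction. We also stack between scales, and use the support of the weights to decide where to search next. Our two optimizers are standard: a fixed-step form of matching pursuit (Mallat and Zhang, 1993), and the method of Frank and Wolfe (1956).

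Learning intersections of halfspaces under well-behaved distributions goes back to Baum (1990), Blum and Kannan (1997), and the random sampling algorithm of Vempala (2010a). The closest results are the two quoted in Section 1. Step 0 is the principal component step of Vempala (2010b). Our analysis of it uses the approximate integration by parts satisfied by near-extremizers of the Poincaré inequality, as in Courtade and Fathi (2020).

The one-sided problem is the reliable learning model of Kalai, Kanade and Mansour (2012), up to exchanging the labels. For one Gaussian halfspace of bias $\alpha$ (the mass of its smaller side), Diakonikolas, Ren and Zarifis (2024) obtained complexity
$$d^{O(\log\min\{1/\alpha,1/\varepsilon\})}\cdot\min\bigl\{2^{\log(1/\varepsilon)^{O(\log(1/\alpha))}},\ 2^{\operatorname{poly}(1/\varepsilon)}\bigr\}.\tag{5}$$
They also proved a statistical query lower bound of $d^{\Omega(\log(1/\alpha))}$, and left open whether the second factor in (5) can be made polynomial in $1/\varepsilon$.

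Several of our tools have precedents. Growing a list of Fourier candidates and pruning it by an energy bound is the scheme of Goldreich and Levin (1989) and Kushilevitz and Mansour (1993), who use queries. Refining an estimate through Fourier information at successive scales appears in Chen, Li and Song (2020), for mixed linear regression. A run in Step 1 is one step of the tensor power method. Its analysis is in the spirit of the random reweighting of Barak, Kelner and Steurer (2015).

Polynomial algorithms have recently been found for related models, including positive sums of ReLUs (Diakonikolas, Diakonikolas, Wang and Zarifis, 2026; Zheng, 2026) and mixed linear regression (Diakonikolas and Kane, 2025; Cao, Qi and Wang, 2026). Those models are positive sums of $k$ simple terms. The indicator of a polytope is a product of $k$ terms, and its moment tensors need not have low rank. Our argument uses no rank bound on these tensors.

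## 5 Theoretical Analysis

We first show that ridges exist, then that the stacked runs follow them, and finally that this suffices for learning.

### 5.1 Persistence of Ridges

Positive examples near a facet force a large value of $|\Phi|$ in every octave, whatever the other facets are.

**Lemma 1.** *Suppose that $v\cdot x\le b$ almost surely on $\{y=1\}$. For every $s>0$,*
$$\max_{s\le t\le2s}|\Phi(tv)|\ \ge\ \Bigl(\mathbb E\bigl[y\,e^{-s(b-v\cdot x)}\bigr]\Bigr)^5.$$

These large values survive the projection in Step 0. Write $\xi_W$ for the projection of $\xi$ on $W$.

**Lemma 2.** *In the noiseless case, suppose that $\|\hat\Sigma-\Sigma\|_{\rm op}\le\tau^6/2$. If $|\xi|\le1/\tau$ and $|\Phi(\xi)|\ge2\tau$, then $\xi_W$ is heavy and $|\xi-\xi_W|\le\sqrt{2L}$.*

### 5.2 Stacking Loses No Mode

The next two lemmas concern one stage at which the accuracy bounds in (E2) hold. They assume nothing about how the label depends on $x$.

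**Lemma 3.** *If $\xi^*$ is heavy and $\rho<|\xi^*-c|\le R$, then a run from $c$ ends within $\rho$ of $\xi^*$ with probability at least $e^{-8M}$.*

**Lemma 4.** *Step 2 gives positive weight to at most $65\tau^{-2}$ points. Every heavy frequency within $\rho$ of $\Xi$ is within $10\rho$ of one of these points.*

The search thus shrinks the uncertainty from $R$ to $R/100$. Stacking enlarges it to $R/10$, and in return resets the size of the list. The remaining factor of ten pays for the move to the next octave.

**Corollary 5.** *Fix $v\in W$ with $|v|\le1$, and an integer $1\le j_0\le J$. Suppose that for each $0\le j<j_0$ there is $s_j\in[2^j,2^{j+1}]$ such that $s_jv$ is heavy. With probability at least $1-\tau$, some $\tilde v\in\mathcal L_{j_0}$ satisfies $|\tilde v-v|\le2^{-j_0}R/4$.*

### 5.3 From Ridges to the Polytope

A facet with few positive examples nearby may have a short ridge. Such a facet also needs less accuracy, and the two effects balance.

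**Lemma 6.** *Assume (2) and $\mathbb Ey\ge2\beta$. If the projection is used, assume also that $\|\hat\Sigma-\Sigma\|_{\rm op}\le\tau^6/2$. For each $\ell$, with probability at least $1-\tau$, some $H_\ell\in\mathcal H$ satisfies*
$$\gamma\bigl(\{v_\ell\cdot x>b_\ell\}\setminus H_\ell\bigr)\le\beta,\qquad \Pr(y=1,\ x\in H_\ell)\le2\beta.$$

**Theorem 7 (noiseless labels).** *Let $K$ be any intersection of $k$ halfspaces in $\mathbb R^d$, and let $y=\mathbf 1_K(x)$. With probability at least $0.9$, the algorithm returns an intersection $\hat K$ of $O((k/\varepsilon)^3)$ halfspaces with $\gamma(\hat K\triangle K)\le\varepsilon$. Its sample size and running time are at most*
$$d^{O(1)}\min\bigl\{(k/\varepsilon)^{O(\log2k)},\ 2^{O(k)}\varepsilon^{-O(1)}\bigr\}.$$

**Theorem 8 (one-sided noise).** *Assume only (2). With probability at least $0.9$, the algorithm with $W=\mathbb R^d$ returns an intersection $\hat K$ of $O((k/\varepsilon)^3)$ halfspaces with*
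$$\Pr(y=1,\ x\notin\hat K)\le\varepsilon/2,\qquad \gamma(\hat K\setminus K)\le\varepsilon/2.\tag{6}$$
*Its sample size and running time are at most $(2d)^{O(\log(k/\varepsilon))}$.*

All implied constants are absolute.

## 6 Examples

### 6.1 Many Facets and High Accuracy

The table compares Theorem 7 with the best of the bounds quoted in Section 1.

| Regime | Earlier bound | Theorem 7 |
|---|---|---|
| $k=d,\ \varepsilon=1/d$ | $2^{O(d\log d)}$ | $d^{O(\log d)}$ |
| $k=\lceil\log d\rceil,\ \varepsilon=1/d$ | $d^{O(\log d)}$ | $d^{O(1)}$ |
| $k=d,\ \varepsilon=2^{-d}$ | $(1/\varepsilon)^{O(d)}$ | $(1/\varepsilon)^{O(1)}$ |
| $\varepsilon$ constant | $d^{O(1)}k^{O(\log k)}$ | $d^{O(1)}k^{O(\log k)}$ |

### 6.2 Reliable Learning

Let the labels be arbitrary. Let $\mathrm{OPT}$ be the infimum of $\Pr(y=0,\ x\in K)$ over intersections of at most $k$ halfspaces satisfying (2). Applying Theorem 8 to a set within $\varepsilon/2$ of this infimum gives
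$$\Pr(y=1,\ x\notin\hat K)\le\varepsilon,\qquad \Pr(y=0,\ x\in\hat K)\le\mathrm{OPT}+\varepsilon.$$
This is the reliable learning guarantee.

For $k=1$ and $d\ge2$, the cost is $d^{O(\log(1/\varepsilon))}$ at every bias. Whenever $\alpha\le\varepsilon^{\Omega(1)}$, this removes the exponential second factor from (5). In high dimension and at bias of order $\varepsilon$, the statistical query lower bound quoted in Section 4 has an exponent of the same order.

## 7 Discussion

### 7.1 What Stacking Contributes

The algorithm never decides which facet a run belongs to, or whether a run succeeded. If we kept all runs, their number would grow by a polynomial factor at each of logarithmically many stages. The cost would then be $(k/\varepsilon)^{O(\log(k/\varepsilon))}$, which is not polynomial in $1/\varepsilon$ even for fixed $k$. Stacking prevents this growth because each retained run must reduce a bounded prediction loss. Its stopping rule ensures that no discovered mode is left unrepresented.

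### 7.2 What Remains Open

We have not obtained time $\operatorname{poly}(d,k,1/\varepsilon)$ for all $k$. The only superpolynomial cost is handling polynomials of degree $O(\log(k/\varepsilon))$ in $k$ variables. The lower bound for reliable learning suggests that removing this cost would require more than the one-sidedness used here. We also do not obtain the bias-dependent bound $d^{O(\log(1/\alpha))}\operatorname{poly}(1/\varepsilon)$ for reliable learning when $\alpha$ is large.

## Appendix A: Proofs

We use four standard facts.

- **(F1)** If $X$ is Poisson with mean $\mu$, then $\Pr(X\le\mu/2)\le e^{-\mu/8}$ and $\Pr(X\ge2\mu)\le e^{-\mu/3}$. If $Z$ is standard normal, then $\Pr(|Z|>B)\le e^{-B^2/2}=\beta$.
- **(F2)** A complex-valued polynomial $f$ of degree at most $q$ in real Gaussian variables satisfies $\mathbb E|f|^4\le9^q(\mathbb E|f|^2)^2$ (hypercontractivity; Janson, 1997, Chapter 5).
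- **(F3)** If $\nu$ is $\gamma$ conditioned on a convex set of positive measure, then $\operatorname{Var}_\nu f\le\mathbb E_\nu|\nabla f|^2$ for smooth Lipschitz real $f$ (Brascamp and Lieb, 1976).
- **(F4)** If $G$ is bounded and continuous on the closed upper half-plane and holomorphic inside it, then for $s>0$,
$$\log|G(is)|\le\frac1\pi\int_{\mathbb R}\frac{s\log|G(t)|}{s^2+t^2}\,dt$$
(Garnett, 1981, Chapter II).

The Hermite generating function gives
$$e^{i\zeta\cdot x}=e^{-|\zeta|^2/2}\sum_\alpha\frac{(i\zeta)^\alpha}{\sqrt{\alpha!}}h_\alpha(x),\qquad \Phi(c+\zeta)=e^{-|\zeta|^2/2}\sum_\alpha a_\alpha(c)\frac{(i\zeta)^\alpha}{\sqrt{\alpha!}}.\tag{7}$$
Since $\sum_{|\alpha|=q}\zeta^{2\alpha}/\alpha!=|\zeta|^{2q}/q!$, the degree-$q$ part of $e^{i\zeta\cdot x}$ has squared norm $\Pr(\mathrm{Poisson}(|\zeta|^2)=q)$. By Bessel's inequality, $\sum_\alpha|a_\alpha(c)|^2\le1$.

### A.1 Proof of Lemma 1

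Let $G(z)=\mathbb E[y\,e^{iz(b-v\cdot x)}]$. Since $b-v\cdot x\ge0$ on $\{y=1\}$, this function satisfies the hypotheses of (F4), and $|G|\le1$. For real $t$, we have $|G(t)|=|G(-t)|=|\Phi(tv)|$.

Let $\kappa\le1$ be the maximum in the lemma. The kernel in (F4) gives the set $\{s\le|t|\le2s\}$ the mass
$$\frac2\pi(\arctan2-\arctan1)=0.204\ldots>\frac15.$$
On this set $|G|\le\kappa$, and elsewhere $\log|G|\le0$. Hence $\mathbb E[y\,e^{-s(b-v\cdot x)}]=G(is)\le\kappa^{1/5}$. ∎

### A.2 Proof of Lemma 2

There is nothing to prove if $\xi\in W$. Otherwise $k<d$, and we write $\xi=\xi_W+t_0u$, with $t_0>0$ and $u$ a unit vector orthogonal to $W$. Let $\nu=\gamma(\cdot\mid K)$.

By (F3), $\Sigma\preceq I$. Also, $\Sigma$ is the identity on the orthogonal complement of the normals $v_\ell$. Its $(k+1)$st smallest eigenvalue is therefore $1$. Weyl's inequality gives $u^\top\hat\Sigma u\ge1-\tau^6/2$, so $u^\top\Sigma u\ge1-\tau^6$.

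By (F3), the bilinear form
$$Q(f,g)=\mathbb E_\nu[\nabla f\cdot\nabla g]-\operatorname{Cov}_\nu(f,g)$$
is positive semidefinite on real functions. For $f(x)=u\cdot x$, we have $Q(f,f)\le\tau^6$. Applying Cauchy–Schwarz to the real and imaginary parts of a complex $g$ gives
$$|Q(f,g)|\le\tau^3\bigl(\mathbb E_\nu|\nabla g|^2\bigr)^{1/2}.$$

Take $g(x)=e^{i(\xi_W+tu)\cdot x}$ with $0\le t\le t_0$. Write $\varphi(t)=\mathbb E_\nu g$ and $\mu_u=\mathbb E_\nu[u\cdot x]$. Then $Q(f,g)=it\varphi+i\varphi'+\mu_u\varphi$, so
$$|\varphi'(t)+(t-i\mu_u)\varphi(t)|\le\tau^3|\xi|.$$
Integrating with the factor $e^{t^2/2-i\mu_ut}$ yields
$$|\varphi(t_0)|\le e^{-t_0^2/2}|\varphi(0)|+t_0\tau^3|\xi|\le e^{-t_0^2/2}|\varphi(0)|+\tau.$$
Multiplying by $\gamma(K)\le1$, we get $2\tau\le|\Phi(\xi)|\le e^{-t_0^2/2}|\Phi(\xi_W)|+\tau$. Both conclusions follow, since $|\Phi|\le1$. ∎

### A.3 Proof of Lemma 3

For a polynomial $f=\sum_\alpha f_\alpha z^\alpha/\sqrt{\alpha!}$ and a standard complex Gaussian $z$, put $\|f\|^2=\mathbb E|f(z)|^2=\sum_\alpha|f_\alpha|^2$. This norm is invariant under rotations. Homogeneous polynomials of different degrees are orthogonal. If $f$ is homogeneous of degree $s$, differentiating the monomials gives $\mathbb E|\nabla f|^2=s\|f\|^2$.

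*A useful degree exists.* Write $\zeta=\xi^*-c$, $u=\zeta/|\zeta|$ and $\mu=|\zeta|^2\in(\rho^2,R^2]$. Let $\pi_q$ be the Poisson probabilities with mean $\mu$, and set
$$\theta_q=\sqrt{q!}\sum_{|\alpha|=q}a_\alpha(c)\frac{u^\alpha}{\sqrt{\alpha!}}.$$
Cauchy–Schwarz gives $|\theta_q|^2\le\sum_{|\alpha|=q}|a_\alpha(c)|^2$, so $\sum_q|\theta_q|^2\le1$. By (7),
$$\Phi(\xi^*)=\sum_qi^q\sqrt{\pi_q}\,\theta_q.$$
By (F1), the terms with $q\notin(\mu/2,2\mu)$ contribute at most $(2e^{-\mu/8})^{1/2}\le\tau/2$ in absolute value. At most $2R^2$ terms remain, so one of them has
$$|\theta_q|\ge\frac{\tau}{2\sqrt2R}\ge2\tau^2,\qquad 5\cdot10^7L=\rho^2/2<q\le M.$$
The run selects this $q$ with probability $1/M$. By (E2), its polynomial then satisfies $\|p\|\le2$ and $\sqrt{q!}\,|p(u)|\ge\tau^2$.

*The gradient can align with $u$.* Apply a real rotation so that $u=e_1$. Write $z=(z_1,z')$ and
$$p(z)=\sum_{s=0}^q\frac{z_1^{q-s}}{\sqrt{(q-s)!}}f_s(z'),$$
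where $f_s$ is homogeneous of degree $s$. Then $\sum_s\|f_s\|^2\le4$ and $|f_0|\ge\tau^2$.

The variable $t=|z_1|^2$ is standard exponential, so it lies in $[4q,5q]$ with probability at least $e^{-4q}/2$. Fix such a $z_1$. Let $\mathbb E'$ and $\nabla'$ denote expectation and gradient in $z'$. With $\omega_s=t^{q-s}\|f_s\|^2/(q-s)!$, orthogonality gives
$$\mathbb E'|\partial_1p|^2=\sum_s\frac{(q-s)^2}{t}\omega_s,\qquad \mathbb E'|\nabla'p|^2=\sum_ss\,\omega_s.$$
Since $q!/(q-s)!\le q^s$ and $t\ge4q$, we have $\omega_s\le4^{-s}\tau^{-4}\|f_s\|^2\omega_0$. Using $s4^{-s}\le2^{-s}$,
$$\sum_{s>6L}s\,\omega_s\le4\cdot2^{-6L}e^{4L}\omega_0\le\omega_0.$$
Put $\Omega=\sum_{s\le6L}\omega_s>0$. As $6L\le q/2$,
$$\mathbb E'|\nabla'p|^2\le7L\Omega,\qquad \mathbb E'|\partial_1p|^2\ge\frac{q\Omega}{20}\ge2.5\cdot10^6L\Omega.$$
Let $Z=|\partial_1p|^2-300^2|\nabla'p|^2$. These two bounds, followed by Cauchy–Schwarz and (F2), give
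$$\tfrac12\mathbb E'|\partial_1p|^2\le\mathbb E'Z\le\mathbb E'\bigl[|\partial_1p|^2\mathbf 1_{Z>0}\bigr]\le3^q\,\mathbb E'|\partial_1p|^2\,\Pr(Z>0\mid z_1)^{1/2}.$$
Therefore $\Pr(Z>0\mid z_1)\ge9^{-q}/4$.

*The run lands near $\xi^*$.* Suppose $Z>0$. Then $|V|\ge|\nabla p|/\sqrt2>0$, while the component of $V$ orthogonal to $u$ has length at most $|\nabla p|/300$. The angle between $V$ and the line through $u$ thus has sine at most $\sqrt2/300$. So for some sign $\sigma$,
$$\bigl|\sigma V/|V|-u\bigr|\le2/300.$$
With probability at least $1/600$, the step length satisfies $\bigl|\sigma U-|\zeta|\bigr|\le R/300$. In that case
$$\bigl|UV/|V|-\zeta\bigr|\le R/300+2R/300=\rho.$$
The overall success probability is at least
$$\frac1M\cdot\frac{e^{-4M}}2\cdot\frac{9^{-M}}4\cdot\frac1{600}\ge e^{-8M}.\qquad∎$$

### A.4 Proofs of Lemma 4 and Corollary 5

*The stacking loop stops by its own rule.* The cap on updates gives the bound on the support, and ensures $\|w\|_1\le2/\eta$ throughout. By (E2), each coordinate of $\hat A-\hat\Gamma w$ is within $\tau^3(1+2/\eta)\le\eta$ of the same coordinate of $A-\Gamma w$.

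Since $\Gamma_{\xi\xi}=1$, every update lowers the true loss (3) by at least $2\eta^2-\eta^2=\eta^2$. The loss starts at no more than $1$ and is nonnegative. Hence there are at most $\eta^{-2}$ updates, and the cap is not reached. At termination,
$$\|w\|_1\le1/\eta,\qquad (A-\Gamma w)_\xi<3\eta\quad\text{for all }\xi.\tag{8}$$

*A run near a heavy frequency is predictive.* Let $\xi^*$ be heavy, and let $\xi\in\Xi$ satisfy $|\xi-\xi^*|\le\rho$. Write $a=(a_\alpha(\xi))_{|\alpha|\le m}$. Splitting (7) at degree $m$ gives
$$\tau\le|a|+\Pr\bigl(\mathrm{Poisson}(\rho^2)>m\bigr)^{1/2}\le|a|+e^{-\rho^2/6}\le|a|+\tau/4.$$
In particular $\hat a\ne0$, and
$$A_\xi=|\hat a|^{-1}\operatorname{Re}\sum_\alpha a_\alpha\overline{\hat a_\alpha}\ge|\hat a|-\tau^2\ge|a|-2\tau^2\ge\tau/2=4\eta.$$
By (8), $(\Gamma w)_\xi>\eta$. Some $\xi'$ with $w_{\xi'}>0$ therefore has $\Gamma_{\xi\xi'}>\eta^2$.

*Correlated runs are close.* We can write $g_\xi\bar g_{\xi'}=e^{i(\xi'-\xi)\cdot x}f(x)$, where $f$ is a product of two polynomials of degree at most $m$ and norm one. By Cauchy–Schwarz and (F2), $\|f\|_{L^2(\gamma)}\le3^m$. Only the Hermite degrees up to $2m$ of the exponential contribute to the expectation. If $|\xi-\xi'|^2\ge40m$, then (7) and (F1) would give
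$$|\Gamma_{\xi\xi'}|\le3^m\Pr\bigl(\mathrm{Poisson}(|\xi-\xi'|^2)\le2m\bigr)^{1/2}\le3^me^{-5m/2}\le e^{-m}<\eta^2.$$
Hence $|\xi-\xi'|^2<40m\le81\rho^2$, and $|\xi'-\xi^*|\le10\rho$. This proves Lemma 4. ∎

For Corollary 5, we show inductively that $\mathcal L_j$ contains a point $\tilde v$ with $|\tilde v-v|\le2^{-j}R/4$. This holds for $j=0$.

Given such a point with $j<j_0$, choose $t\in I_j$ with $|t-s_j|\le1$. The center $c=t\tilde v$ satisfies
$$|c-s_jv|\le R/2+1\le R.$$
Either $c$ is itself within $\rho$ of $s_jv$, or Lemma 3 applies. In the second case, the probability that all runs from $c$ miss is at most $\exp(-e^M)\le\tau^2/2$.

Lemma 4 now supplies a point $\xi'$ of positive weight with $|\xi'-s_jv|\le R/10$. Then $\xi'/t\in\mathcal L_{j+1}$, and
$$|\xi'/t-v|\le2^{-j}(R/10+1)\le2^{-(j+1)}R/4.$$
Including the failure of (E2), each stage fails with probability at most $\tau^2$. Finally, $J\tau^2\le\tau$. ∎

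### A.5 Proof of Lemma 6

Drop the index $\ell$. If $b>B$, the empty set works by (F1). Assume $b\le B$.

By continuity and (2), there is $r>0$ such that
$$\Pr(y=1,\ v\cdot x>b-r)=\beta.\tag{9}$$
The standard normal density is less than $1$, so $r\ge\beta$. Moreover, $\Pr(v\cdot x\le b-r)\ge\mathbb Ey-\beta\ge\beta$, which forces $b-r\ge-B$. Thus $[b-r,b]\subset[-B,B]$.

Let $j_0$ be the least integer with $2^{j_0}>L/(10r)$. Since $r\le2B$, we have $j_0\ge1$. Since $2^{j_0}\le L/(5\beta)\le1/\tau$, we have $j_0\le J$.

For $0\le j<j_0$, equation (9) gives $\mathbb E[y\,e^{-2^j(b-v\cdot x)}]\ge\beta e^{-L/10}$. By Lemma 1, there is $s_j\in[2^j,2^{j+1}]$ with
$$|\Phi(s_jv)|\ge\beta^5e^{-L/2}\ge2\tau.$$
Each $s_j$ is at most $1/\tau$. By Lemma 2, or trivially when $W=\mathbb R^d$, each $s_jv_W$ is heavy. The case $j=j_0-1$ also gives
$$|v-v_W|\le2^{1-j_0}\sqrt{2L}\le2^{-j_0}R/4.$$

Apply Corollary 5 to $v_W$, conditionally on Step 0. With probability at least $1-\tau$, some $\tilde v\in\mathcal L_{j_0}$ satisfies
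$$|\tilde v-v|\le2^{-j_0}R/2\le\frac{5rR}{L}=\frac{5\cdot10^6\,r}{\sqrt L}\le\frac r{4B}.$$
The last inequality uses $L=5\cdot10^{14}B^2$. By (F1), we then have $|(\tilde v-v)\cdot x|\le r/4$ outside a set of Gaussian measure at most $\beta$.

The interval $[b-3r/4,\,b-r/4]$ has length at least $\beta/2$, so it contains a grid point $\tilde b$. Take $H=\{\tilde v\cdot x>\tilde b\}$. Outside the exceptional set,
$$v\cdot x>b\ \Longrightarrow\ x\in H\ \Longrightarrow\ v\cdot x>b-r.$$
Together with (9), this proves both claims. ∎

### A.6 Proofs of Theorems 7 and 8

*Step 4 terminates.* An update multiplies $\lambda+P_w(x)$ by $1+\Delta(x)$, where
$$\Delta=\frac{\lambda^2}2\cdot\frac{\mathbf 1_H-P_w}{\lambda+P_w},\qquad |\Delta|\le\lambda/2.$$
By (4) and $P_w/(\lambda+P_w)\le1$, we have $\mathbb E_N[(1-y)\Delta]\ge\lambda^2/2$. Since $\log(1+\Delta)\ge\Delta-\Delta^2$, the score $\Psi$ rises by at least $\lambda^2/4$.

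The range of $\Psi$ has length at most $\log(1+1/\lambda)\le1/\lambda$. So there are at most $4\lambda^{-3}$ updates, and $S=\{P_w>0\}$ is a union of at most $T$ retained sets. When the loop stops, (4) fails for every retained $H$, and hence
$$\mathbb P_N(y=0,\ x\in H\setminus S)\le2\lambda.\tag{10}$$

*Accuracy.* Assume (E1). If Step 0 returns the empty set, then $\mathbb Ey\le\varepsilon/2$ and (6) holds. Otherwise $\mathbb Ey\ge\varepsilon/4\ge2\beta$. Assume further that (E3) holds and that all $k$ sets $H_\ell$ of Lemma 6 exist. The total failure probability is at most $0.03+k\tau<0.1$.

By the screening rule and (E3),
$$\Pr(y=1,\ x\in S)\le3\beta T+\beta\le\varepsilon/2.$$

By Lemma 6 and (E3), every $H_\ell$ is retained, and
$$\mathbb P_N\Bigl(x\notin K\cup\bigcup_\ell H_\ell\Bigr)\le(k+1)\beta.$$
Almost surely, all sample points outside $K$ have $y=0$. Applying (10) to each $H_\ell$, and then (E3) once more, gives
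$$\gamma(\hat K\setminus K)=\Pr(x\notin K\cup S)\le(k+2)\beta+2k\lambda\le\varepsilon/2.$$
This proves (6). In the noiseless case, the two quantities in (6) add up to $\gamma(\hat K\triangle K)$.

*Cost.* Put $D=\binom{n+M}{M}$. The cap in Step 2 gives $|\mathcal L_j|\le65\tau^{-3}$ for every outcome. Since $e^M=\tau^{-O(1)}$, the numbers of centers, runs and dictionary members are all $\tau^{-O(1)}$. It remains to check the sample sizes.

- For (E1), write $\Sigma$ in terms of $\mathbb Ey$, $\mathbb E[yx]$ and $\mathbb E[yxx^\top]$. The summands have entrywise variance at most $3$, and $\mathbb Ey\ge\varepsilon/4$ whenever an accurate first test is passed. By Chebyshev's inequality, $(d/\tau)^{O(1)}$ samples suffice.
- For (E2), a coefficient vector estimated from $N$ samples has mean squared error at most $D/N$. The summands for $A$ have variance at most $1$, and those for $\Gamma$ have variance at most $9^m=\tau^{-O(1)}$ by (F2). By Chebyshev's inequality and a union bound, $D\tau^{-O(1)}$ samples suffice.
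- For (E3), Hoeffding's inequality and a union bound show that $O(\beta^{-2}T\log(2|\mathcal H|))$ samples suffice.

Every polynomial we evaluate has at most $D$ terms and degree at most $M$. The total cost is therefore $(dD/\tau)^{O(1)}$.

Recall that $1/\tau=(k/\varepsilon)^{O(1)}$ and $M=O(\log(k/\varepsilon))$. In the noiseless case $n\le k$, so
$$D\le\min\{(k+1)^M,\ 2^{k+M}\},$$
which gives Theorem 7. In the one-sided case $D\le(d+1)^M$, which gives Theorem 8. ∎
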